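\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\def\R{{\mathbb R}} \def\C{{\mathbb C}} \def\HH{{\mathbb H}}
\def\OO{{\mathbb O}} \def\F{{\mathbb F}}
\def\sd{{\mathsf d}} \def\E{{\mathcal E}}
\DeclareMathOperator{\tr}{tr} \DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ad}{ad} \DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Div}{div} \DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title{Minimal Fillings near Symmetric Spaces of Higher Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the minimal filling conjecture of Burago and Ivanov for all metrics
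close to a large class of symmetric metrics of arbitrary rank. A compact region
with such a metric has less volume than any other Riemannian manifold whose
boundary distances are at least as large. The class includes the spaces of
positive definite matrices, the non-compact real Grassmannians, the Siegel
spaces, all spaces of complex type or of rank one, and all of their products.
The proof combines an explicit retraction, controlled by the majorization of
weights, with first integrals of the perturbed geodesic flow.
\end{abstract}

\maketitle

\section{Introduction}

Let $D$ be a compact Riemannian manifold with boundary. A \emph{competitor} of
$D$ is a compact Riemannian manifold $M$, of any topology and not necessarily
orientable, such that $\partial M=\partial D$ and
\[
 d_M(x,y)\ge d_D(x,y)\qquad\text{for all } x,y\in\partial D .
\]
Following Gromov \cite{Gr}, one calls $D$ a \emph{minimal filling} if
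$\vol M\ge\vol D$ for every competitor. It is a \emph{strict} minimal filling
if equality forces $M$ to be isometric to $D$ by a map fixing the boundary. We
say that $D$ is \emph{simple} if it is simply connected, has strictly convex
boundary, and has no conjugate points. Burago and Ivanov \cite{BI1,BI2}
conjectured that every simple manifold is a strict minimal filling, which would
imply Michel's boundary rigidity conjecture. The principal evidence is the
following result, due to them in constant curvature and to Ruan \cite{Ru} in
the remaining cases.\footnote{The Euclidean case is stated in \cite{BI1} for
orientable competitors. For the unperturbed metrics of rank one, the result goes
back to Besson, Courtois and Gallot \cite{BCG}. A \emph{region} is a compact
connected submanifold of codimension zero with smooth boundary.}

\begin{theorem}\label{thm:known}
Let $D$ be a region in a Euclidean space or in a symmetric space of negative
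curvature. Then $(D,g)$ is a strict minimal filling for every metric $g$
sufficiently close to the symmetric one.
\end{theorem}

Thin tubular neighborhoods of submanifolds of simple manifolds were recently
added to the list of examples \cite{Thin}. There are also local results
\cite{CDS,Iv}, in which the competitor is required to be close to $D$.
Here we extend Theorem \ref{thm:known} to arbitrary rank. We prove it for every
Riemannian product of Euclidean spaces, negatively curved symmetric spaces, and
spaces $G/K$ in which $G$ is either a complex simple group or one of
\begin{equation}\label{eqn:list}
\begin{gathered}
 \mathrm{SL}(m,\R),\quad \mathrm{SL}(m,\HH),\quad \mathrm{SO}(p,q),\quad
 \mathrm{Sp}(2m,\R),\quad \mathrm{SO}^*(2m),\\
 \mathrm{SU}(m,m),\quad \mathrm{Sp}(m,m),\quad E_{6(6)},\quad E_{7(7)}.
\end{gathered}
\end{equation}
The full conjecture remains open, and some symmetric spaces are not covered;
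see Remark \ref{rem:remaining}.

The proofs of Theorem \ref{thm:known} use distance-like functions whose
gradients point in every direction, so that they can be weighted by Liouville
measure for any metric. In higher rank our gradients fill only a small orbit in
the unit sphere, and a perturbation of the metric destroys the isotropy on which
the sharp volume bound depends. Restoring it exactly is the main new step.

In Section \ref{sec:sym}, we introduce \emph{summing systems}, which are
retractions from a function space onto a manifold with a sharp bound on their
derivative. We construct them for the spaces above (Propositions
\ref{prop:rank1} and \ref{prop:balanced}). Only the unperturbed metric is
involved at this stage.

In Section \ref{sec:ray}, we show that a small divergence-free tensor is the
second moment of a small first integral of the geodesic flow, uniformly in the
metric (Proposition \ref{prop:integrals}). We use this to correct the weights of
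a summing system after a perturbation (Proposition \ref{prop:family}).

In Section \ref{sec:fill}, we prove our main result (Theorem \ref{thm:main}):
if a Hadamard manifold has a summing system, then all nearby metrics are strict
minimal fillings.

\section{Symmetric spaces}\label{sec:sym}

Throughout the paper, $(X,g_0)$ is a Hadamard manifold of dimension $n$.

\subsection{Summing systems}

Consider the following data. Let $\Theta$ be a finite disjoint union of closed
manifolds with a smooth positive measure $d\theta$, and let $\lambda>0$ be a
locally constant function on $\Theta$. Let $B_\theta(x)$ be a smooth function on
$\Theta\times X$ with $|\nabla B_\theta|\equiv1$, and write $B(x)$ for the
function $\theta\mapsto B_\theta(x)$. Let $m$ be a smooth map from $\Theta$ to a
finite-dimensional real vector space $E$, and set
\[
 \Sigma(b)=\int_\Theta e^{-\lambda b(\theta)}m(\theta)\,d\theta,
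 \qquad b\in L^\infty(\Theta).
\]
Finally, let $\pi$ be a smooth map into $X$, defined on an open subset of $E$
that contains every $\Sigma(b)$. The derivative of $\Pi=\pi\circ\Sigma$ is
\[
 d\Pi_b(f)=\int_\Theta f(\theta)I_b(\theta)\,d\theta,\qquad
 I_b(\theta)=-\lambda e^{-\lambda b(\theta)}\,d\pi_{\Sigma(b)}(m(\theta)).
\]

\begin{definition}\label{def:summing}
These data form a \emph{summing system} on $X$ if:
\begin{enumerate}
\item $\Pi(B(x))=x$ for all $x\in X$,
\item $\int_\Theta|I_b(\theta)|\,d\theta\le n$ for all $b\in L^\infty(\Theta)$,
\item $Z_\theta(x):=I_{B(x)}(\theta)$ never vanishes.
\end{enumerate}
\end{definition}

Since $\Sigma(b)$ is linear in $e^{-\lambda b}$, weak-$*$ compactness shows that
$\Sigma$ and $\Pi$ map each set $\{\|b\|_\infty\le R\}$ to a compact set.
Differentiating (i) gives
\begin{equation}\label{eqn:john}
 \int_\Theta Z_\theta\otimes dB_\theta\,d\theta=\mathrm{Id}.
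\end{equation}

\begin{lemma}\label{lem:basic}
In a summing system, $Z_\theta=w_\theta\nabla B_\theta$ for a smooth positive
function $w$ on $\Theta\times X$, and $\Div Z_\theta=0$ for every $\theta$.
\end{lemma}

\begin{proof}
By \eqref{eqn:john} and (ii), we have
$n=\int\langle Z_\theta,\nabla B_\theta\rangle\,d\theta
\le\int|Z_\theta|\,d\theta\le n$. Together with (iii), this gives the first
claim. For $f\in L^\infty(\Theta)$, put $\Psi_t(x)=\Pi(B(x)+tf)$. By (ii), the
singular values of $d\Psi_t$ have sum at most $n$, so the Jacobian of $\Psi_t$
is at most $1$. As $\Psi_0$ is the identity, the derivative of the Jacobian at
$t=0$ vanishes. This derivative is $\int f\Div Z_\theta\,d\theta$, and $f$ is
arbitrary.
\end{proof}

\begin{example}\label{ex:products}
On $X=\R$, take $\Theta$ to be a point, $B(x)=x$, $\lambda=m=1$ and $\pi=-\log$.
Summing systems on $X_1$ and $X_2$ give one on $X_1\times X_2$, with
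$\Theta=\Theta_1\sqcup\Theta_2$, $E=E_1\oplus E_2$ and $\pi=\pi_1\times\pi_2$.
If distances in $X$ are multiplied by $c>0$, we replace $(B,\lambda)$ by
$(cB,\lambda/c)$. It therefore suffices to treat irreducible symmetric spaces,
in any convenient normalization.
\end{example}

\subsection{Rank one}

The next construction is a variant of the barycenter maps used in
\cite{BCG,BI2,Ru}.

\begin{proposition}\label{prop:rank1}
Every symmetric space of negative curvature has a summing system.
\end{proposition}

\begin{proof}
Let $X$ be a hyperbolic space over $\F\in\{\R,\C,\HH,\OO\}$ with maximal
sectional curvature $-1$, and let $d=\dim_\R\F$. Let $\Theta$ be the ideal
boundary, $d\theta$ the visual probability measure at a point $o$, and
$B_\theta$ the Busemann functions vanishing at $o$. The visual measure at $x$ is
$e^{-(n+d-2)B_\theta(x)}d\theta$. If $P_\theta$ is the orthogonal projection
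onto the $\F$-line through $\nabla B_\theta$, then
$\Hess B_\theta=\mathrm{Id}+P_\theta-2\nabla B_\theta\otimes dB_\theta$, so
\[
 \Hess e^{2B_\theta}=2e^{2B_\theta}(\mathrm{Id}+P_\theta).
\]
The functions $m(\theta)=e^{2B_\theta}$ span a finite-dimensional space $E$,
because they are matrix coefficients of one finite-dimensional spherical
representation \cite[ch.~V, Theorem 4.1]{He}. Take $\lambda=n+d$. The functions
$\Sigma(b)$ form an open subset of $E$, and each is proper with positive
definite Hessian. Let $\pi$ send such a function to its minimum point. Then (i)
holds, since $\nabla B_\theta(x)$ has mean zero for the visual measure at $x$.

At $x=\Pi(b)$, let $\mu$ be the probability measure proportional to
$e^{-\lambda b(\theta)+2B_\theta(x)}d\theta$, and let $S=\int P_\theta\,d\mu$.
Implicit differentiation gives
\[
 I_b(\theta)\,d\theta=\lambda(\mathrm{Id}+S)^{-1}\nabla B_\theta\,d\mu(\theta),
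\]
and (iii) follows. Any polynomial in $S$ compresses to a scalar on each
$\F$-line. For $\F\ne\OO$, this holds because it is symmetric and $\F$-linear.
For $\F=\OO$, the projections onto lines are $\frac12(\mathrm{Id}+\gamma(t))$
with $|t|=1$, where $\gamma$ is the Clifford action of $\R^9$ on $\R^{16}$.
Polynomials in $S$ then have the form $a\,\mathrm{Id}+\gamma(t')$, and compress
to $a+\langle t,t'\rangle$. By the Cauchy--Schwarz inequality,
\[
 \Big(\int|I_b|\,d\theta\Big)^2
 \le\lambda^2\int\big\langle(\mathrm{Id}+S)^{-2}\nabla B_\theta,
 \nabla B_\theta\big\rangle\,d\mu
 =\frac{\lambda^2}{d}\tr\big(S(\mathrm{Id}+S)^{-2}\big).
\]
The eigenvalues of $S$ lie in $[0,1]$ and sum to $d$, and $s/(1+s)^2$ is concave
on $[0,1]$. The right-hand side is therefore at most
$\lambda^2(1+d/n)^{-2}=n^2$.
\end{proof}

\subsection{Higher rank}

Let $G$ be a connected non-compact simple Lie group with finite center, with
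Cartan decomposition $\mathfrak g=\mathfrak k+\mathfrak p$, Iwasawa
decomposition $G=KAN$, and restricted Weyl group $W$. Let $V$ be a nontrivial
finite-dimensional real representation of $G$, with an inner product for which
$K$ acts orthogonally and $\mathfrak p$ acts symmetrically. We give
$\mathfrak p$ the inner product $\tr_V(YY')$, and use it to regard restricted
weights as elements of $\mathfrak a$.

\begin{definition}\label{def:balanced}
We call $V$ \emph{balanced} if it has a dominant restricted weight $\omega$ such
that:
\begin{enumerate}
\item $\omega$ is orthogonal to all simple restricted roots but one,
\item $\omega$ majorizes the restricted weights of $V$, meaning that they all
lie in the convex hull of $W\omega$,
\item the orthogonal projection $P_\omega$ onto the weight space $V_\omega$ has
scalar average $\int_KkP_\omega k^{-1}\,dk$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:balanced}
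If $G$ has a balanced representation, then $X=G/K$ has a summing system.
\end{proposition}

\begin{proof}
Let $\mathcal P$ be the cone of positive definite operators in
$E=\mathrm{Sym}(V)$, with the metric
$\frac14\tr\big((\Sigma^{-1}d\Sigma)^2\big)$. The map $gK\mapsto gg^T$
identifies $X$ with a complete totally geodesic submanifold of $\mathcal P$. Let
$\pi:\mathcal P\to X$ be the nearest point projection. It is $G$-equivariant,
and in Mostow's coordinates \cite{Mo} on $\mathcal P$ it is given by
\[
 \pi(e^Ye^{2\nu}e^Y)=e^{2Y},\qquad
 Y\in\mathfrak p,\quad \nu\in\mathfrak p^\perp\subset E .
\]
We first show that
\begin{equation}\label{eqn:proj}
 |d\pi_\Sigma(\dot\Sigma)|\le\tfrac12|\omega|\tr(\Sigma^{-1}\dot\Sigma)
 \qquad\text{whenever }\dot\Sigma\ge0 .
\end{equation}
By equivariance we may take $\Sigma=e^{2\nu}$ with $\nu\perp\mathfrak p$. If
$\dot\Sigma$ has coordinates $(Y,\dot\nu)$, then the left-hand side is $|Y|$,
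and
\[
 T:=e^{-\nu}\dot\Sigma e^{-\nu}
 =2\cosh(\ad\nu)Y+2\,\frac{\sinh\ad\nu}{\ad\nu}\,\dot\nu .
\]
We apply $\ad\nu/\sinh\ad\nu$ and pair with $Y$, which eliminates $\dot\nu$.
Now $t\coth t\ge1$, and $t/\sinh t$ is the Fourier transform of a probability
density $p$, namely a multiple of a dilate of $\operatorname{sech}^2$. Hence
\[
 2|Y|^2\le\Big\langle Y,\frac{\ad\nu}{\sinh\ad\nu}\,T\Big\rangle
 =\int_\R\tr\big(Ye^{is\nu}Te^{-is\nu}\big)\,p(s)\,ds .
\]
The norm on $\mathfrak a$ is convex and $W$-invariant, so every weight majorized
by $\omega$ has norm at most $|\omega|$. Since $Y$ is $K$-conjugate into
$\mathfrak a$, its eigenvalues are at most $|\omega||Y|$. As $T\ge0$ and
$e^{is\nu}$ is unitary, the integral is at most $|\omega||Y|\tr T$. This proves
\eqref{eqn:proj}.

Now take $\Theta=K$ with its Haar measure, and define
\[
 m(k)=\frac{kP_\omega k^{-1}}{\dim V_\omega},\qquad
 B_k(x)=\frac1{2|\omega|}\log\tr\big(x^{-1}m(k)\big),\qquad x=gg^T .
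\]
Write $g^{-1}k\in\kappa e^HN$, with $\kappa\in K$ and $H\in\mathfrak a$.
Definition \ref{def:balanced}(ii) implies that $N$ fixes $V_\omega$ pointwise,
so
\begin{equation}\label{eqn:iwasawa}
 g^{-1}m(k)(g^{-1})^T=e^{2\langle\omega,H\rangle}m(\kappa),\qquad
 B_k(x)=\langle\omega,H\rangle/|\omega| .
\end{equation}
The orthogonal projection of $m(\kappa)$ to $\mathfrak p$ is $\Ad_\kappa\omega$.
Identifying $T_xX$ with $\mathfrak p$ by means of $g$, we obtain
$\nabla B_k(x)=-\Ad_\kappa\omega/|\omega|$, which is a unit vector.

Let $Q$ be the maximal parabolic subgroup defined by $\omega$. Since $V_\omega$
is the top eigenspace of $\omega$, the function $m$ descends to
$K/(K\cap Q)=G/Q$. The sum of the roots in the nilradical of $Q$, with
multiplicity, is invariant under the stabilizer of $\omega$ in $W$, so it equals
$c\,\omega$ for some $c>0$. The Jacobian of $k\mapsto\kappa$ on $G/Q$ is then
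$e^{-c\langle\omega,H\rangle}$; see \cite[ch.~VII]{Kn}. With
$\lambda=(c+2)|\omega|$, formula \eqref{eqn:iwasawa} gives
\[
 g^{-1}\Sigma(B(x))(g^{-1})^T
 =\int_Ke^{-c\langle\omega,H\rangle}m(\kappa)\,dk
 =\int_Km(k)\,dk=\frac{\mathrm{Id}}{\dim V}.
\]
Thus $\Sigma(B(x))$ is a positive multiple of $x$, and $\Pi(B(x))=x$. The last
equality also shows that every $\Sigma(b)$ is positive definite. By
\eqref{eqn:proj},
\begin{equation}\label{eqn:sum}
 \int_K|I_b|\,dk\le\tfrac12\lambda|\omega|\tr\big(\Sigma(b)^{-1}\Sigma(b)\big)
 =\tfrac12\lambda|\omega|\dim V .
\end{equation}
When $b=B(x)$, the operator $\nu$ above is scalar, and
$d\pi_\Sigma(m(k))=\frac12\tr(\Sigma^{-1}m(k))\Ad_\kappa\omega$. Hence $Z_k$ is
a positive multiple of $\nabla B_k$, and \eqref{eqn:sum} is an equality. Taking
the trace of \eqref{eqn:john} now shows that the constant in \eqref{eqn:sum} is
$n$.
\end{proof}

For $\mathrm{SL}(m,\R)$ acting on $\R^m$, the operator $\Sigma(b)$ is a multiple
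of the inertia tensor of a star body, as in the Binet--Legendre construction
\cite{MT}. The Fourier representation of $t/\sinh t$ is a standard device in
matrix analysis; see \cite{Bh}.

The following examples cover all groups of rank at least two named in the
introduction. Conditions (i) and (ii) of Definition \ref{def:balanced} are
evident in each case. We write $\Omega$ for the average in (iii).

\begin{example}\label{ex:irreducible}
The symmetric operator $\Omega$ commutes with $K$, and with every orthogonal
operator that commutes with $G$. It is scalar if these operators together act
irreducibly over $\R$. This applies to the standard representations of
$\mathrm{SL}(m,\R)$, $\mathrm{SL}(m,\HH)$ and $\mathrm{Sp}(2m,\R)$, where $K$ is
transitive on the unit sphere. It applies to $\mathrm{SO}^*(2m)$ on $\HH^m$,
which is irreducible under $\mathrm U(m)\times\mathrm{Sp}(1)$. It applies to a
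fundamental representation of a complex simple group, by the unitary trick.
Finally, the representations of $E_{6(6)}$ on $\R^{27}$ and of $E_{7(7)}$ on
$\R^{56}$ remain irreducible under $\mathrm{Sp}(4)$ and $\mathrm{SU}(8)$
respectively.
\end{example}

\begin{example}\label{ex:equal}
Let $\mathrm{SO}_0(m,m)$ with $m\ge3$, or $\mathrm{SU}(m,m)$ or
$\mathrm{Sp}(m,m)$ with $m\ge2$, act on $V=\F^m\oplus\F^m$. The summands are
inequivalent irreducible $K$-modules of equal dimension. Since $V_\omega$ is an
isotropic line, $\Omega$ has the same trace on both, and so it is scalar.
\end{example}

\begin{example}\label{ex:spin}
Let $p<q$, and let $\gamma_1,\dots,\gamma_{p+q}$ be anticommuting Hermitian
involutions of a complex vector space $V$. In the resulting representation of
$\mathrm{Spin}_0(p,q)$, the algebra $\mathfrak k$ is spanned by the products
$\gamma_a\gamma_b$ with $a<b\le p$ or $p<a<b$, and $\mathfrak a$ is spanned by
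$T_l=i\gamma_l\gamma_{p+l}$, $1\le l\le p$. We have
$P_\omega=\prod_l\frac12(\mathrm{Id}+T_l)$. Conjugation by
$\gamma_{p+l}\gamma_{p+q}\in K$ changes the sign of $T_l$ and fixes the other
$T_{l'}$. Hence $\Omega=2^{-p}\,\mathrm{Id}$.
\end{example}

\section{Ray transforms}\label{sec:ray}

From now on $n\ge2$. Fix concentric closed balls
$U\subset U_1\subset U_2\subset U_3$ in $X$, with strictly increasing radii. Let
$g_j$ be metrics that converge to $g_0$ in $C^\infty$ and agree with $g_0$
outside a compact subset of the interior of $U$. We always take $j$ large; in
particular, $(U_3,g_j)$ is simple. The letters $C$ and $c$ denote positive
constants independent of $j$.

\subsection{Background on tensor tomography}

Let $\sd_j$ be the symmetrized covariant derivative of $g_j$ on $1$-forms. For a
symmetric $2$-tensor $S$ and a unit vector $v$ at $x$, let $\gamma$ be the
maximal geodesic of $(U_3,g_j)$ tangent to $v$, and define
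\[
 \mathcal I_jS(x,v)=\int S(\dot\gamma,\dot\gamma)\,dt,\qquad
 N_jS(x)=\int_{|v|=1}\mathcal I_jS(x,v)\,v^\flat\otimes v^\flat\,dv .
\]
Here $dv$ is the uniform probability measure. We identify $X$ with $\R^n$ to
define the Sobolev norms $\|\cdot\|_t$, and write $H^t_U$ for the tensors of
class $H^t$ supported in $U$. Fix a smooth cutoff $\chi$ that equals $1$ on
$U_2$ and is supported in the interior of $U_3$. We use four standard facts.

\begin{itemize}
\item[(a)] On compactly supported tensors, $N_j\sd_j=0$. By Santal\'o's formula,
$N_j$ is symmetric in $L^2(g_j)$, and for smooth $S$ the equality
$\langle N_jS,S\rangle=0$ implies $\mathcal I_jS=0$.

\item[(b)] In the interior of $U_3$, the operator $N_j$ is pseudodifferential of
order $-1$, and the kernel of its principal symbol is the range of the symbol of
$\sd_j$ \cite{SSU,SU}. Its Schwartz kernel is
$|x-y|^{1-n}a_j\big(x,|x-y|,\frac{y-x}{|y-x|}\big)$, where $a_j$ is smooth and
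is computed from the exponential map. Thus $a_j\to a_0$ smoothly, and
$\chi N_j\to\chi N_0$ in norm as operators $H^t_U\to H^{t+1}$.

\item[(c)] If $S$ is smooth on $U_1$ and has integral zero along every maximal
geodesic of $(U_1,g_0)$, then $S=\sd_0v$ for a smooth $v$ vanishing on
$\partial U_1$. This is the theorem of Pestov and Sharafutdinov for nonpositive
curvature; see \cite{PS} and \cite[ch.~4]{Sh}.

\item[(d)] For every bounded smooth domain $\mathcal O$ and every integer $t$,
\[
 \|v\|_{H^{t+1}(\mathcal O)}\le
 C\big(\|\sd_0v\|_{H^t(\mathcal O)}+\|v\|_{H^t(\mathcal O)}\big).
\]
This form of Korn's inequality follows from Ne\v cas's inequality
$\|f\|_{H^{t}(\mathcal O)}\le
C(\|\partial f\|_{H^{t-1}(\mathcal O)}+\|f\|_{H^{t-1}(\mathcal O)})$, valid for
all integers $t$ \cite{AG}. Indeed, the second derivatives of $v$ are linear
combinations of first derivatives of $\sd_0v$, up to terms of lower order.
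\end{itemize}

\subsection{First integrals}

Paternain and Zhou \cite{PZ} proved that, on a fixed simple manifold, the
property in (c) is equivalent to the existence of first integrals with any
prescribed divergence-free second moment. We need a version with bounds that are
uniform in the metric.

\begin{proposition}\label{prop:integrals}
Let $T_j$ be smooth symmetric $2$-tensors on $U_1$ that are divergence-free for
$g_j$ and tend to zero in $C^\infty$. Then there are functions $f_j$ on the unit
tangent bundle of $(U,g_j)$ that are constant along geodesics and satisfy
$\|f_j\|_{C^2}\to0$ and
\[
 \int_{|v|=1}f_j(x,v)\,v^\flat\otimes v^\flat\,dv=T_j(x),\qquad x\in U .
\]
\end{proposition}

\begin{proof}
Fix an integer $s>n/2+2$ and let $t=-s-1$. For $S\in H^t_U$, put
\[
 [S]_j=\inf\big\{\|S-\sd_jv\|_t:\ v\in H^{t+1}_U\big\}.
\]
The main task is to prove that
\begin{equation}\label{eqn:stability}
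 [S]_j\le C\|\chi N_jS\|_{t+1}.
\end{equation}

We begin with $g_0$. By (b), there are properly supported pseudodifferential
operators $P_1$ and $P_{-1}$, of orders $1$ and $-1$, such that near $U_1$ the
operator $\mathrm{Id}-P_1\chi N_0-\sd_0P_{-1}$ is smoothing. Let $v_0=P_{-1}S$
and $\Xi=\|\chi N_0S\|_{t+1}+\|S\|_{t-1}$. Then $S-\sd_0v_0$ has $H^t$ norm at
most $C\Xi$ on the interior of $U_1$. On the annulus
$\mathcal O=\operatorname{int}U_1\setminus U$ we have $S=0$, so (d) gives
$\|v_0\|_{H^{t+1}(\mathcal O)}\le C\Xi$. Extend $v_0|_{\mathcal O}$ to a form
$v_1$ with $\|v_1\|_{t+1}\le C\Xi$. The restriction of $v_0-v_1$ to the interior
of $U_1$ belongs to $H^{t+1}_U$, and therefore
\begin{equation}\label{eqn:fredholm}
 [S]_0\le C\big(\|\chi N_0S\|_{t+1}+\|S\|_{t-1}\big).
\end{equation}

Suppose next that $\chi N_0S=0$. Then $S-\sd_0v_0$ is smooth on $U_1$, and $v_0$
is smooth off $U$. Let $\chi_1$ be a cutoff that equals $1$ near $U$ and is
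supported in the interior of $U_1$. The tensor $S'=S-\sd_0(\chi_1v_0)$ is
smooth, and $\mathcal I_0S'=0$ by (a). By (c), $S'=\sd_0v'$ with $v'=0$ on
$\partial U_1$. Thus $S=\sd_0v$, where $v=\chi_1v_0+v'$. On the connected set
$U_1\setminus U$, the form $v$ is dual to a Killing field that vanishes on the
hypersurface $\partial U_1$, so it is zero there. Hence $S\in\sd_0H^{t+1}_U$.

If \eqref{eqn:stability} failed for $g_0$, there would be tensors $S_i$ with
$[S_i]_0=1$, $\|S_i\|_t\le2$ and $\|\chi N_0S_i\|_{t+1}\to0$. A subsequence
would converge weakly in $H^t$ and strongly in $H^{t-1}$. By the previous
paragraph, the limit would be $\sd_0v$ with $v\in H^{t+1}_U$. Applying
\eqref{eqn:fredholm} to $S_i-\sd_0v$ gives a contradiction.

We now pass to $g_j$. The operator $\sd_0$ has injective symbol and is injective
on $H^{t+1}_U$, so $\|v\|_{t+1}\le C\|\sd_0v\|_t$ on that space. Given $S$, we
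can therefore choose $v\in H^{t+1}_U$ with
$\|S-\sd_0v\|_t\le C\|\chi N_0S\|_{t+1}$ and $\|v\|_{t+1}\le C\|S\|_t$. Since
$\sd_j\to\sd_0$ and $\chi N_j\to\chi N_0$ in norm,
\[
 [S]_j\le C\|\chi N_jS\|_{t+1}+o(1)\|S\|_t .
\]
Only the last term changes when an element of $\sd_jH^{t+1}_U$ is added to $S$.
We may thus replace it by $o(1)[S]_j$ and absorb it, which proves
\eqref{eqn:stability}.

Finally, $T_j$ annihilates $\sd_jH^{t+1}_U$ in the $L^2(g_j)$ pairing, so
\[
 |\langle S,T_j\rangle|\le o(1)[S]_j\le o(1)\|\chi N_jS\|_{-s},
 \qquad S\in H^t_U .
\]
By the Hahn--Banach theorem, there are $h_j$ with $\|h_j\|_s\to0$ such that
$\langle S,T_j\rangle=\langle\chi N_jS,h_j\rangle$ for all such $S$. This means
that $N_j(\chi h_j)=T_j$ on $U$. Since $H^s\subset C^2$, the functions
$f_j=\mathcal I_j(\chi h_j)$ have the required properties.
\end{proof}

\subsection{Perturbed weights}

Suppose that $X$ has a summing system. We enlarge its parameter space to
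$\widehat\Theta=\Theta\sqcup\Theta'$, where $\Theta'=\partial U_3$ carries a
fixed smooth probability measure $d\theta$.

\begin{proposition}\label{prop:family}
There are positive numbers $\delta_j\to0$ and functions $B^j_\theta(x)$,
$w^j_\theta(x)$ on $\widehat\Theta\times U$ with the following properties. Let
$\mu_j$ be the measure equal to $d\theta$ on $\Theta$ and to
$\delta_j\,d\theta$ on $\Theta'$, and put
$Z^j_\theta=w^j_\theta\nabla B^j_\theta$.
\begin{enumerate}
\item With respect to $g_j$, we have
\[
 |\nabla B^j_\theta|=1,\qquad \Div Z^j_\theta=0,\qquad
 \int_{\widehat\Theta}Z^j_\theta\otimes dB^j_\theta\,d\mu_j=\mathrm{Id}.
\]
\item The functions $B^j$ and $w^j$ converge in $C^2$, and the limit of $w^j$ is
positive. On $\Theta$, the limits are $B$ and $w$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $R$ such that $B_\theta>-R$ on $U_1$ for all $\theta\in\Theta$, and let
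$H_\theta=\{B_\theta=-R\}$. The gradient lines of $B_\theta$ are geodesics
normal to $H_\theta$, and they define a diffeomorphism
$H_\theta\times\R\to X$. The $g_j$-geodesics with the same initial vectors define
maps that converge to it smoothly on compact sets, jointly with $\theta$. On a
suitable fixed bounded cylinder, these maps are therefore diffeomorphisms onto
neighborhoods of $U_1$. Let $B^j_\theta+R$ be the resulting time coordinate. It
has unit gradient by the Gauss lemma. Let $\tilde w^j_\theta$ solve the
transport equation $\Div(\tilde w^j_\theta\nabla B^j_\theta)=0$ with initial
value $w_\theta$ on $H_\theta$. Then $B^j\to B$ smoothly, and Lemma
\ref{lem:basic} shows that $\tilde w^j\to w$ smoothly. By \eqref{eqn:john}, the
tensors
\[
 T_j=g_j-\int_\Theta\tilde w^j_\theta\,dB^j_\theta\otimes dB^j_\theta\,d\theta
\]
tend to zero in $C^\infty(U_1)$. They are divergence-free, by the transport
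equation and because the gradient lines of $B^j_\theta$ are geodesics. Let $f_j$
be given by Proposition \ref{prop:integrals}, and choose $\delta_j\to0$ so
slowly that $\|f_j\|_{C^2}/\delta_j\to0$.

For $\theta\in\Theta'$, let $B^j_\theta$ be the distance from $\theta$ in
$(U_3,g_j)$. For $x\in U$, the map $\theta\mapsto\nabla B^j_\theta(x)$ is a
diffeomorphism onto the unit sphere. Let $J^j_\theta(x)\,d\theta$ be the
pullback of $dv$. In the coordinates $(x,\theta)$, the geodesic flow is the
gradient flow of $B^j_\theta$ with $\theta$ fixed. Liouville's theorem thus says
that $\Div(J^j_\theta\nabla B^j_\theta)=0$. Define
\[
 w^j_\theta=
 \begin{cases}
 (1-\delta_j)\,\tilde w^j_\theta,&\theta\in\Theta,\\
 \big(n+\frac{1-\delta_j}{\delta_j}f_j(x,\nabla B^j_\theta)\big)J^j_\theta,
 &\theta\in\Theta'.
 \end{cases}
\]
Then (ii) holds, and $\Div Z^j_\theta=0$ because $f_j$ is a first integral.
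Moreover,
\[
 \int w^j_\theta\,dB^j_\theta\otimes dB^j_\theta\,d\mu_j
 =(1-\delta_j)(g_j-T_j)+\delta_jg_j+(1-\delta_j)T_j=g_j. \qedhere
\]
\end{proof}

\section{Minimal fillings}\label{sec:fill}

We can now state our main result.

\begin{theorem}\label{thm:main}
Let $(X,g_0)$ be a Hadamard manifold of dimension $n\ge2$ that has a summing
system, and let $D\subset X$ be a region. There are $r$ and $\varepsilon>0$ such
that $(D,g)$ is a strict minimal filling for every smooth metric $g$ with
$\|g-g_0\|_{C^r(D)}<\varepsilon$.

In particular, this holds when $X$ is a product, with arbitrary scalings, of
Euclidean spaces, negatively curved symmetric spaces, and symmetric spaces of
complex simple groups or of the groups in \eqref{eqn:list}.
\end{theorem}

The second assertion follows from the first and Section \ref{sec:sym}. For the
first, it suffices to take any sequence $g_j\to g_0$ in $C^\infty(D)$ and prove
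that $(D,g_j)$ is a strict minimal filling for all large $j$. We follow the
scheme of Burago and Ivanov \cite{BI1,BI2}: we build a retraction that expands
volume by at most a small quadratic error, and then compose it with a
compression.

Extend the $g_j$ to $X$ so that they converge smoothly and equal $g_0$ outside a
fixed compact set. Fix $R_0>\max_{\Theta\times D}|B|$. Choose a ball $U$ whose
interior contains that compact set, the region $D$, and
$\{\Pi(b):\|b\|_\infty\le R_0\}$. Apply Proposition \ref{prop:family}, fix $R_1$
larger than $|B^j|$ on $\Theta'\times D$ for all $j$, and set
\[
 \mathcal B=\big\{b\in L^\infty(\widehat\Theta):\
 |b|\le R_0\text{ on }\Theta,\ |b|\le R_1\text{ on }\Theta'\big\}.
\]
Below, unmarked integrals are taken against $\mu_j$, and $\|\cdot\|$ is the norm
of $L^2(\mu_j)$. Constants and $o(1)$ terms are uniform in $x\in U$, in
$b\in\mathcal B$, and in the competitor.

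\subsection{The retraction}

Put $\lambda=1$ on $\Theta'$. For $b\in\mathcal B$ and $x\in U$, define
\begin{equation}\label{eqn:u}
 \varphi=b-B^j(x),\qquad u=\frac{1-e^{-\lambda\varphi}}{\lambda}.
\end{equation}
There is a constant $R_2$ such that $|\varphi|\le R_2$. We call $u$
\emph{admissible} if it comes from some $\varphi$ with this bound. In that case
$c\le1-\lambda u\le C$ and $c\|\varphi\|\le\|u\|\le C\|\varphi\|$.

Let $k_\theta(x)=-\lambda e^{-\lambda B_\theta(x)}m(\theta)$ for
$\theta\in\Theta$, and extend both $k_\theta$ and $Z_\theta$ by zero to
$\Theta'$. Using the exponential map of $g_0$, set
$Y(x,s)=\exp_x^{-1}\pi\big(\Sigma(B(x))+s\big)$ and
\[
 \E_j(x,u)=Y\Big(x,\int uk_\theta(x)\Big)
 +\int u\,\big(Z^j_\theta(x)-Z_\theta(x)\big)\ \in\ T_xX .
\]
This is defined when $u$ is admissible, and also when $\|u\|$ is small. For
admissible $u$, the first term is $\exp_x^{-1}\Pi(B(x)+\varphi|_\Theta)$. The
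second term is chosen so that
\begin{equation}\label{eqn:linear}
 \E_j(x,u)=\int uZ^j_\theta(x)+O(\|u\|^2),
\end{equation}
and this expansion may be differentiated in $x$. Since $\mu_j(\Theta')\to0$,
\begin{equation}\label{eqn:small}
 \|Z^j(x)-Z(x)\|+\|\partial_x(Z^j-Z)(x)\|=o(1).
\end{equation}
The derivative of $\E_j$ in $u$ is integration against
\[
 V_j(\theta)=\partial_sY\cdot k_\theta+Z^j_\theta-Z_\theta .
\]
Let $\nabla\E_j$ be the $g_j$-covariant derivative in $x$ at fixed $u$, and
define
\begin{equation}\label{eqn:A}
\begin{gathered}
 A_j=\int(1-\lambda u)V_j\otimes dB^j_\theta-\nabla\E_j,\\
 I^j(\theta)=(1-\lambda u)A_j^{-1}V_j(\theta),\qquad
 \ell_j(x,u)=\int|I^j|_{g_j}.
\end{gathered}
\end{equation}
If $u$ is given by \eqref{eqn:u} with $b$ fixed, then $-A_j$ is the covariant
derivative of the vector field $x\mapsto\E_j(x,u)$. We use the index $0$ for the
same objects formed from $g_0$, $B$ and $Z$, with $\Theta'$ omitted.

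\begin{lemma}\label{lem:quadratic}
For large $j$ and admissible $u$, the operator $A_j$ is invertible, and
\[
 \ell_j(x,u)\le n+o(1)\|u\|^2 .
\]
Moreover, there is $r_0>0$, independent of $j$, such that for admissible $u$
with $\|u\|\le r_0$ and almost every $\theta$,
\begin{equation}\label{eqn:direction}
 |I^j(\theta)|\ge c,\qquad
 \Big|\frac{I^j(\theta)}{|I^j(\theta)|}-\nabla B^j_\theta\Big|\le C\|u\| .
\end{equation}
\end{lemma}

\begin{proof}
First consider $j=0$, and let $b_0=B(x)+\varphi|_\Theta$ and $z=\Pi(b_0)$. Then
\[
 A_0=\Hess_x\tfrac12d(\cdot,z)^2\ge\mathrm{Id},\qquad
 I^0=A_0^{-1}\,(d\exp_x^{-1})_z\,I_{b_0}.
\]
In a Hadamard manifold $\exp_x^{-1}$ is $1$-Lipschitz, so $\ell_0\le n$ for
admissible $u$.

In coordinates, $A_j$ is a fixed smooth function of $x$, of the Christoffel
symbols of $g_j$, and of the integrals
\[
\begin{gathered}
 \int uk,\qquad\int u\,\partial_xk,\qquad\int u(Z^j-Z),\qquad
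 \int u\,\partial_x(Z^j-Z),\\
 \int(1-\lambda u)\,k\otimes dB^j,\qquad\int(1-\lambda u)(Z^j-Z)\otimes dB^j .
\end{gathered}
\]
These are uniformly bounded affine functions of $u\in L^2(\mu_j)$. By
\eqref{eqn:small}, their constant terms and linear parts differ in norm by
$o(1)$ from those for $j=0$. Hence $A_j-A_0=o(1)$ and $\ell_j-\ell_0=o(1)$,
uniformly over admissible $u$. This gives invertibility. It also gives the bound
on $\ell_j$ when $\|u\|\ge r_0$, for any fixed $r_0>0$.

At $u=0$ we have $V_j=Z^j$, and $A_j=\mathrm{Id}$ by Proposition
\ref{prop:family}. Therefore
\begin{equation}\label{eqn:near}
 A_j^{-1}V_j(\theta)=w^j_\theta\nabla B^j_\theta+O(\|u\|)
\end{equation}
uniformly in $\theta$. Since $w^j\ge c$, this proves \eqref{eqn:direction} for
small $r_0$. On the whole ball $\|u\|\le r_0$ in $L^2(\mu_j)$, the functions
$a_j(\theta,u)=|A_j^{-1}V_j(\theta)|_{g_j}$ are then smooth in $u$, with two
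derivatives bounded uniformly in $j$ and $\theta$. For $\theta\in\Theta$, the
difference $a_j-a_0$ tends to zero with two derivatives, uniformly in $\theta$.
The second derivative of $\ell_j$ in the direction $f$ is
\[
 \int\Big((1-\lambda u)\,\partial_u^2a_j(f,f)
 -2\lambda f\,\partial_ua_j(f)\Big).
\]
By the Cauchy--Schwarz inequality, $\Theta'$ contributes
$O(\delta_j^{1/2}\|f\|^2)$ to this integral. Thus
$\partial_u^2(\ell_j-\ell_0)=o(1)$ on the ball.

It remains to compute the first-order behavior at $u=0$. Using
\eqref{eqn:near}, \eqref{eqn:A} and \eqref{eqn:linear} in turn, we find
\begin{align*}
 \ell_j(x,u)&=\int\langle I^j,\nabla B^j_\theta\rangle+O(\|u\|^2)
 =n+\tr(A_j^{-1}\nabla\E_j)+O(\|u\|^2)\\
 &=n+\int u\Div Z^j_\theta+O(\|u\|^2)=n+O(\|u\|^2).
\end{align*}
The same holds for $j=0$, so $\ell_j-\ell_0$ and its derivative vanish at $u=0$.
Taylor's formula and the bound $\ell_0\le n$ finish the proof.
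\end{proof}

For $b\in\mathcal B$, consider the vector field $x\mapsto\E_j(x,u)$ on $U$, with
$u$ as in \eqref{eqn:u}. It converges in $C^1$, uniformly in $b$, to
$x\mapsto\exp_x^{-1}\Pi(b|_\Theta)$. The limit fields form a compact family.
Each has a single zero, which is nondegenerate and lies in the interior of $U$.
For large $j$, our field therefore has a unique zero $\Pi_j(b)\in U$. Since
$\E_j(x,0)=0$, we have $\Pi_j(B^j(x))=x$ for $x\in D$. By the implicit function
theorem, $\Pi_j$ is $C^1$ for the supremum norm, with
\begin{equation}\label{eqn:dPi}
 (d\Pi_j)_b(f)=\int fI^j .
\end{equation}

\subsection{The volume inequality}

Let $M$ be a competitor of $(D,g_j)$. Each function $B^j_\theta|_{\partial D}$
is $1$-Lipschitz for $d_M$. Extend it to $M$ by
$\min_{p\in\partial M}\big(B^j_\theta(p)+d_M(p,\cdot)\big)$, and truncate at
$\pm R_0$ for $\theta\in\Theta$ and at $\pm R_1$ for $\theta\in\Theta'$. This
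gives a $1$-Lipschitz map $b:M\to\mathcal B$. Define the Lipschitz maps
\[
 F=\Pi_j\circ b,\qquad q(y)=\|b(y)-B^j(F(y))\|^2 .
\]
On $\partial M$, the map $F$ is the identity and $q=0$.

By the theorems of Rademacher and Fubini, for almost every $y\in M$ the gradient
$\xi_\theta=\nabla b_\theta(y)$ exists for almost every $\theta$, and
$|\xi_\theta|\le1$. Fix such a $y$. By \eqref{eqn:dPi} and dominated
convergence, $F$ is differentiable at $y$ with derivative
$L=\int I^j\otimes db_\theta$. Using the polar decomposition, identify $T_yM$
isometrically with $(T_{F(y)}X,g_j)$ so that $L$ is positive semidefinite. Set
\[
 \eta=\int\big(|I^j|-\langle I^j,\xi_\theta\rangle\big)\ge0,\qquad
 \Delta=\eta+|L-\mathrm{Id}|^2 .
\]
Lemma \ref{lem:quadratic} gives $\tr L\le n+o(1)q-\eta$, and shows that $L$ and
$\Delta$ are bounded. So is $q$. On a bounded interval of nonnegative $t$, we
have $t\le\exp(t-1-c(t-1)^2)$. Applying this to the eigenvalues of $L$ yields
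\begin{equation}\label{eqn:det}
 \det L\le1+o(1)\,q-c\,\Delta .
\end{equation}

We next claim that
\begin{equation}\label{eqn:dq}
 |dq|\le C(q+\Delta).
\end{equation}
Since $|dq|\le2\sqrt q\,\|\xi-L\nabla B^j\|$, it is enough to prove that
$\|\xi-L\nabla B^j\|^2\le C(q+\Delta)$. If $\|u\|>r_0$, this holds because the
left-hand side is bounded and $q\ge c$. Otherwise, let $e=I^j/|I^j|$. As
$|\xi|\le1$, we have $|\xi-e|^2\le2(1-\langle e,\xi\rangle)$. By
\eqref{eqn:direction}, it follows that $\|\xi-e\|^2\le C\eta$ and
$\|e-\nabla B^j\|^2\le Cq$. Also $\|\nabla B^j-L\nabla B^j\|^2\le C\Delta$, and
the claim follows.

We now compress. In global coordinates on $X$, let $\Phi_t$ be the local flow of
\[
 \zeta=-e^{\Lambda x_1}\,\partial/\partial x_1,
\]
and put $\widetilde F(y)=\Phi_{\sigma q(y)}(F(y))$. The constants $\Lambda$ and
$\sigma$ will be chosen below. For large $\Lambda$, we have
$\Div_{g_j}\zeta\le-\frac12\Lambda e^{\Lambda x_1}$ near $U$. Write
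$a=e^{\Lambda x_1(F(y))}$. If $\sigma$ is small in terms of $\Lambda$, then the
Jacobian of $\Phi_{t}$ at $F(y)$, for $t=\sigma q(y)$, is at most
$\exp(-\frac14\Lambda\sigma aq)$. Furthermore,
\[
 d\widetilde F=d\Phi_{t}\circ(L+\sigma\,\zeta\otimes dq).
\]
The determinant is affine along perturbations of rank one, so \eqref{eqn:det}
and \eqref{eqn:dq} give
\[
 |\det(L+\sigma\,\zeta\otimes dq)|\le1+o(1)\,q-c\,\Delta+C_1\sigma a(q+\Delta),
\]
where $c$ and $C_1$ do not depend on $\Lambda$ or $\sigma$. First choose
$\Lambda\ge8C_1$ large enough for the divergence bound. Then choose $\sigma$
small enough for the flow estimate, and such that
$C_1\sigma e^{\Lambda x_1}\le c/2$ on $U$. Finally, take $j$ so large that the
$o(1)$ term is at most $\frac12C_1\sigma\min_Ue^{\Lambda x_1}$. None of these
choices depends on $M$. For some $c'>0$, we obtain
\begin{equation}\label{eqn:jac}
 |\det d\widetilde F|\le e^{-c'(q+\Delta)}\qquad\text{almost everywhere on }M.
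\end{equation}

The map $\widetilde F:M\to X$ is the identity on the boundary, so its degree
modulo $2$ over each interior point of $D$ is $1$. Its image therefore contains
$D$, and the area formula gives
\[
 \vol(D,g_j)\le\int_M|\det d\widetilde F|\le\vol M .
\]

\subsection{The equality case}

Suppose that $\vol M=\vol(D,g_j)$. By \eqref{eqn:jac}, we have $q=\Delta=0$
almost everywhere. Hence $\widetilde F=F$, and $dF$ is a linear isometry almost
everywhere. In particular, $F:M\to(X,g_j)$ is $1$-Lipschitz. By the area
formula, almost every point of $D$ has exactly one preimage, and almost every
point outside $D$ has none. Thus $F(M)=D$, and $F$ preserves the volume of Borel
sets. The remaining argument is standard; compare \cite[Lemma 9.1]{BI1}.

Let $y_1\ne y_2$, and let $\rho\le\frac12d_M(y_1,y_2)$. The open balls of radius
$\rho$ about $y_1$ and $y_2$ are disjoint. Their images lie in a single ball of
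radius $\rho+d(F(y_1),F(y_2))$, whose volume is therefore at least the sum of
theirs. If $y_1$ is an interior point, letting $\rho\to0$ shows that
$F(y_1)\ne F(y_2)$. Since $F$ is also injective on $\partial M$, it is a
homeomorphism onto $D$.

Now take $y_1$ and $y_2$ close to a given interior point, with
$\rho=\frac12d_M(y_1,y_2)$. The same comparison gives
\[
 \big(\rho+d(F(y_1),F(y_2))\big)^n\ge\tfrac32\rho^n .
\]
Hence $F^{-1}$ is locally Lipschitz in the interior of $D$. Its derivative is a
linear isometry almost everywhere, so it is locally $1$-Lipschitz. It follows
that $F$ is an isometry between the interiors of $M$ and $(D,g_j)$, and hence
between their completions. This proves Theorem \ref{thm:main}. \qed

\begin{remark}
The extra directions $\Theta'$ have no counterpart in \cite{BI1,BI2,Ru}, where
the identities of Proposition \ref{prop:family}(i) come directly from Liouville
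measure. For the standard representation of $\mathrm{SL}(m,\R)$, our gradients
at a point form a copy of $\R P^{m-1}$, and the tensors
$dB_\theta\otimes dB_\theta$ span a space of dimension at most
$\binom{m+3}{4}$. When $m\ge4$, this is less than $n(n+1)/2$. Changing the
weights on $\Theta$ alone therefore cannot correct an arbitrary error in
\eqref{eqn:john}, even at a single point.
\end{remark}

\begin{remark}\label{rem:remaining}
Up to isomorphisms in low dimensions, the irreducible spaces of non-compact type
that we have not treated are those of $\mathrm{SU}(p,q)$ and $\mathrm{Sp}(p,q)$
with $2\le p<q$, and those of the nine exceptional real forms other than
$E_{6(6)}$, $E_{7(7)}$ and $F_{4(-20)}$. Sections \ref{sec:ray} and
\ref{sec:fill} use no symmetry, so the theorem would extend to any of these
spaces that has a summing system. We do not know whether they do.
\end{remark}

\end{document}
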